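\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{geometry}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}

\title{On the Maximum Complexity of a Single Cell\\ in an Arrangement of Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an extremal problem that comes from translational motion planning: how many faces can bound one cell in an arrangement of $n$ simplices of dimension $d-1$ in $\R^d$? Aronov and Sharir obtained the upper bound $O(n^{d-1}\log n)$. We show that, for every fixed $d\ge3$, the maximum is
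\[
\Theta(n^{d-1}\alpha(n)),
\]
where $\alpha$ is the inverse Ackermann function. This proves a conjecture of Pach and Sharir. The same upper bound holds for the zone of a convex or bounded-degree algebraic surface in an arrangement of $n$ hyperplanes.
\end{abstract}

\section{Introduction}

A theorem of Hart and Sharir~\cite{HartSharir} on Davenport--Schinzel sequences implies that the lower envelope of $n$ line segments in the plane has $O(n\alpha(n))$ vertices. Wiernik and Sharir~\cite{WiernikSharir} showed that this is tight. Pollack, Sharir and Sifrony~\cite{PSS} extended the upper bound to any one face in an arrangement of $n$ segments. The book~\cite{SharirAgarwal} gives an account of these results and their many applications.

The bound for envelopes has an exact analogue in higher dimensions. By the work of Pach and Sharir~\cite{PachSharir} and Edelsbrunner~\cite{Edelsbrunner}, the maximum complexity of the envelope of $n$ simplices of dimension $d-1$ in $\R^d$ is $\Theta(n^{d-1}\alpha(n))$. A \emph{cell} of the arrangement is a connected component of the complement of the simplices, and its \emph{complexity} is the number of faces of all dimensions on its boundary. Since the envelope bounds the unbounded cell, a cell can have complexity $\Omega(n^{d-1}\alpha(n))$. Pach and Sharir conjectured that this is the correct order of magnitude; see~\cite{PachSharir,Castles}.

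They proved an upper bound of the form $O(n^{d-\eps_d})$ with $\eps_d>0$. In 1994, Aronov and Sharir~\cite{Castles} reduced it to
\[
O(n^{d-1}\log n),
\]
and Tagansky~\cite{Tagansky} later simplified the analysis. To our knowledge, this bound has not been improved since. We prove the conjecture. As is customary, all arrangements are assumed to be in general position.

\begin{theorem}\label{thm:main}
For every fixed $d\ge3$, the maximum complexity of a cell in an arrangement of $n$ simplices of dimension $d-1$ in $\R^d$ is $\Theta(n^{d-1}\alpha(n))$.
\end{theorem}

The \emph{zone} of a surface in an arrangement of hyperplanes consists of the open cells that meet the surface, and its complexity is the sum of their complexities. For convex surfaces and algebraic surfaces of bounded degree, Aronov, Pellegrini and Sharir~\cite{APS} proved the bound $O(n^{d-1}\log n)$. Raz~\cite{Raz} removed the logarithm for the part of the zone that lies outside a convex surface. Our argument improves the bound for the whole zone.

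\begin{theorem}\label{thm:zone}
Fix $d\ge3$ and $D\ge1$. Let $\Sigma\subseteq\R^d$ be the boundary of a convex set or the zero set of a nonzero polynomial of degree at most $D$. Then the zone of $\Sigma$ in an arrangement of $n$ hyperplanes has complexity $O(n^{d-1}\alpha(n))$.
\end{theorem}

\subsection{Background from computational geometry}

Suppose that a polyhedron translates among polyhedral obstacles in $\R^3$. The positions at which it touches an obstacle form a union of triangles and parallelograms. The positions that it can reach from a given start form one cell of their arrangement. The whole arrangement can have cubic size, but only this cell is relevant to the motion.

The bounds in~\cite{APS,Castles} extend the proof of the zone theorem by Edelsbrunner, Seidel and Sharir~\cite{ESS}, in which one object is deleted and the resulting change is averaged over all objects. The change is controlled by the \emph{popular} faces, those that have the given cell or zone on all sides. This leads to a chain of recurrences, one for each dimension of a popular face. The logarithm enters in dimension two.

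Our discharging step is in the spirit of a paper of Wu and Gr\"unewald~\cite{WuGrunewald} on split systems. There, the change caused by deleting an element $x$ is the number of \emph{$x$-pairs}, that is, pairs of splits that differ only at $x$. Wu and Gr\"unewald count these pairs for all $x$ together, and use discharging in a digraph to obtain a recurrence with a fractional coefficient. A popular facet is the geometric counterpart of an $x$-pair. In Section~\ref{sec:two}, we fix a sample of the simplices and count two-dimensional popular faces on all unsampled simplices together. This joint count, combined with a new planar estimate, removes the logarithm. In Section~\ref{sec:digraph}, we treat higher dimensions by discharging. The arcs of our digraph are the edge extensions of Tagansky's charging scheme~\cite{Tagansky}.

\subsection{Notation and terminology}

We abbreviate $J\cup\{a\}$ to $J+a$ and $J\setminus\{a\}$ to $J-a$, and we write $\#J$ for the size of $J$. Chains and homology groups have coefficients in $\F_2$, and $\beta_q=\dim H_q$. Implied constants depend only on $d$, $D$ and the parameter $b$ introduced below.

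Simplices are in \emph{general position} if the affine hulls of faces taken from distinct simplices always intersect in a flat of the expected dimension, the intersection being empty when that dimension is negative. The same convention applies to hyperplanes. The \emph{faces} of an arrangement of simplices are the maximal connected sets whose points lie in the relative interiors of the same faces of the simplices.

\section{Preliminaries}

We prove both theorems in a common setting. Let $d\ge3$, and let $X$ be an index set with $\#X=n\ge d$. For each $a\in X$, let $L_a=\{h_a=0\}$ be a hyperplane in $\R^d$, where $h_a$ is an affine function. Let $\Delta_a\subseteq L_a$ be a compact semi-algebraic set, called a \emph{plate}. For $J\subseteq X$, put
\[
L_J=\bigcap_{a\in J}L_a,\qquad \Delta_J=\bigcap_{a\in J}\Delta_a,\qquad W_J=\bigcup_{a\in J}\Delta_a.
\]
For an integer $b\ge1$, the plates form a \emph{$b$-system} if the following conditions hold.
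\begin{enumerate}[label=(P\arabic*)]
\item The hyperplanes $L_a$ are in general position.
\item If $\#I=d$ and $\Delta_I\ne\emptyset$, then, for every $a\in I$, the point $L_I$ lies in the interior of $\Delta_a$ relative to $L_a$.
\item If $1\le\#J\le d$, then $\sum_q\beta_q(\Delta_J)\le b$.
\end{enumerate}
These conditions pass to subsets of $X$. Simplices in general position form a $1$-system.

Fix a point $o\notin W_X$. For $Y\subseteq X$, let $C_Y$ be the component of $\R^d\setminus W_Y$ that contains $o$. A point $v=L_I$ as in (P2) is called an \emph{inner vertex}. Around each inner vertex $v=L_I$, choose a small open ball $U_v$ such that $U_v\cap L_a\subseteq\Delta_a$ for $a\in I$ and $U_v\cap L_a=\emptyset$ for $a\notin I$. A \emph{corner} at $v$ is a set
\[
(v,\sigma):=\{p\in U_v:\sign h_a(p)=\sigma_a\text{ for all }a\in I\},\qquad \sigma\in\{-1,0,1\}^I.
\]
Its \emph{support} is $\{a\in I:\sigma_a\ne0\}$, and it is an \emph{$i$-corner} if its support has size $i$. The corner is \emph{popular in $Y$} if $I\subseteq Y$ and all $2^{d-i}$ of the $d$-corners at $v$ that agree with $\sigma$ on its support lie in $C_Y$. Let $V_i(Y)$ be the set of $i$-corners that are popular in $Y$. In particular, $V_d(X)$ consists of the $d$-corners contained in $C_X$, and our aim is to bound its size.

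A corner at $L_I$ that is popular in $X$ remains popular in $X-x$ exactly when $x\notin I$. Deleting a plate may also make new corners popular. We record these in the set
\[
N_i:=\{(\gamma,x):x\in X,\ \gamma\in V_i(X-x)\setminus V_i(X)\}.
\]
Counting the pairs $(\gamma,x)$ with $\gamma\in V_i(X-x)$ gives the following identity.

\begin{proposition}\label{prop:deletion}
For every $i$,
\[
\sum_{x\in X}\bigl(\#V_i(X)-\#V_i(X-x)\bigr)=d\,\#V_i(X)-\#N_i.
\]
\end{proposition}

Much of the proof takes place in two-dimensional flats. A finite set $S$ of closed segments of positive length in a plane is \emph{simple} if any two of them are disjoint or cross at a single point interior to both, and no three have a common point. Its \emph{edges} are the components of $\bigcup S$ after all crossings and endpoints are removed. Its \emph{faces} are the components of the complement of $\bigcup S$.

For $J\subseteq X$ with $\#J=d-2$, let $S_J$ consist of the components of positive length of the sets $\Delta_{J+a}$, for $a\in X\setminus J$. We give the components of $\Delta_{J+a}$ the \emph{colour} $a$. By (P1)--(P3), the set $S_J$ is simple, each colour is used at most $b$ times, and the crossings of $S_J$ are exactly the inner vertices in the plane $L_J$.

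We need two known results. The second follows by induction from the Mayer--Vietoris sequence; Basu~\cite{BasuBetti} used it to bound the Betti numbers of arrangements.

\begin{proposition}[\cite{PSS}; see also \cite{SharirAgarwal}]\label{prop:face}
The boundary of any one face of a simple set of $m$ segments contains $O(m\alpha(m))$ crossings.
\end{proposition}

\begin{proposition}\label{prop:mv}
If $A_1,\ldots,A_r$ are subcomplexes of a finite simplicial complex, then
\[
\beta_q(A_1\cup\cdots\cup A_r)\le\sum_{\substack{M\subseteq\{1,\ldots,r\}\\ 1\le\#M\le q+1}}\beta_{q+1-\#M}\Bigl(\bigcap_{j\in M}A_j\Bigr).
\]
\end{proposition}

We also use two standard facts from~\cite[Chapter~9]{BCR}. A compact semi-algebraic set has a semi-algebraic triangulation in which finitely many prescribed closed semi-algebraic subsets are subcomplexes. Subsets of $\R^d$ defined by a bounded number of polynomials of bounded degree fall into finitely many homeomorphism types.

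\section{Popular corners of dimension two}\label{sec:two}

This section is devoted to the following bound.

\begin{theorem}\label{thm:two}
Every $b$-system of $n$ plates satisfies $\#V_2(X)=O(n^{d-1}\alpha(n))$.
\end{theorem}

The proof has two parts. We first show that, in a small sample of the plates, few planar faces contain a popular corner. We then deduce that, in each plane, these corners can be brought into one face by cutting few gaps in the segments.

Let $R\subseteq X$, and let $J\subseteq X\setminus R$ with $\#J=d-2$. An \emph{$R$-pocket} of $J$ is a component of $L_J\setminus(\Delta_J\cap W_R)$ that is contained in $\Delta_J$. It is \emph{popular} if it contains a member of $V_2(X)$. Thus pockets are defined by the sample $R$, while popularity refers to the whole system.

\begin{lemma}\label{lem:pockets}
If $\#R=r$, then the number of popular $R$-pockets, summed over all $J$, is $O(n^{d-3}r^2)$.
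\end{lemma}

\begin{proof}
There are no pockets if $r=0$, so assume that $r\ge1$. Let $B$ be a cube that contains all plates in its interior, and put $\Delta_\emptyset=B$, $L_\emptyset=\R^d$ and $W=W_R$. Triangulate $B$ so that all plates and all sets $L_a\cap B$ are subcomplexes.

For $K\subseteq X\setminus R$ with $\#K=i\le d-3$, set
\[
G_K:=H_{d-i-1}(\Delta_K,\Delta_K\cap W).
\]
Since $\Delta_K\cap W=\bigcup_{a\in R}\Delta_{K+a}$, the exact sequence of the pair, Proposition~\ref{prop:mv} and (P3) give
\[
\dim G_K\le\beta_{d-i-1}(\Delta_K)+\beta_{d-i-2}(\Delta_K\cap W)=O(r^{d-i-1}).
\]
Hence
\begin{equation}\label{eq:obstructions}
\sum_K\dim G_K=O\Bigl(\sum_{i=0}^{d-3}n^ir^{d-i-1}\Bigr)=O(n^{d-3}r^2).
\end{equation}

Let $\Omega_{d-2}$ be the space of $\F_2$-valued functions on the set of popular pockets. For $y\in\Omega_{d-2}$ and $J\subseteq X\setminus R$ with $\#J=d-2$, let $\phi_J(y)$ be the sum of the triangles whose interiors lie in a popular pocket $g$ of $J$ with $y(g)=1$. The boundary of a pocket lies in $W$, so $\phi_J(y)$ is a relative cycle of $(\Delta_J,\Delta_J\cap W)$.

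For $i=d-3,\ldots,0$, we now construct a subspace $\Omega_i\subseteq\Omega_{i+1}$ and, for each $K\subseteq X\setminus R$ of size $i$, a $(d-i)$-chain $\phi_K(y)$ in $\Delta_K$. This chain will depend linearly on $y\in\Omega_i$ and satisfy
\begin{equation}\label{eq:chain}
\partial\phi_K(y)=\sum_{a\in X\setminus(R\cup K)}\phi_{K+a}(y)\qquad\text{modulo chains in }W.
\end{equation}
For $y\in\Omega_{i+1}$, the right-hand side is a relative cycle of $(\Delta_K,\Delta_K\cap W)$. Indeed, if $i=d-3$, then each summand is a relative cycle. If $i<d-3$, then the preceding step shows that its relative boundary is a sum in which each $\phi_{K+a+a'}(y)$ occurs twice. Taking the homology class therefore defines a linear map $\Omega_{i+1}\to G_K$. Let $\Omega_i$ be the intersection of the kernels of these maps over all $K$ of size $i$. Choose chains satisfying~\eqref{eq:chain} for a basis of $\Omega_i$, and extend linearly.

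The codimension of $\Omega_0$ in $\Omega_{d-2}$ is at most the sum in~\eqref{eq:obstructions}. It therefore suffices to prove that $\Omega_0=0$.

Fix $y\in\Omega_0$. The chain $\phi_K=\phi_K(y)$ has full dimension in $L_K$. Its coefficients define a function almost everywhere on $L_K$, which we take to be zero outside $B$. This function is constant on each connected open subset of $L_K$ that avoids the support of $\partial\phi_K$. In particular, $\phi_\emptyset$ is constant on $C_X$, because~\eqref{eq:chain} shows that its boundary lies in $W_X$.

Let $g$ be a popular pocket of $J$, and choose a point $p$ in a popular $2$-corner $(v,\sigma)\subseteq g$. Let $U\subseteq U_v$ be a ball around $p$ that meets no hyperplane $L_a$ with $a\notin J$. For $K\subseteq J$, the hyperplanes indexed by $J\setminus K$ divide $U\cap L_K$ into open orthants. By~\eqref{eq:chain}, the function $\phi_K$ is constant on each of them. Moreover, its values on two orthants adjacent across $L_a$ add up to the value of $\phi_{K+a}$ on the orthant of $U\cap L_{K+a}$ between them.

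Let $s_K\in\F_2$ be the sum of the values of $\phi_K$ over all orthants of $U\cap L_K$. Pairing the orthants across $L_a$ gives $s_K=s_{K+a}$, so $s_\emptyset=s_J=y(g)$. By popularity, all $2^{d-2}$ orthants of $U$ lie in $C_X$. Since their number is even, $s_\emptyset=0$. Thus $y(g)=0$ for every $g$.
\end{proof}

The next three lemmas concern the plane only. Let $S$ be a simple set of $m\ge1$ coloured segments, with each colour used at most $b$ times, and suppose that some faces of $S$ are \emph{marked}. For $T\subseteq S$, a face of $T$ is marked if it contains a marked face of $S$. A \emph{$p$-sample} is obtained by choosing each colour independently with probability $p$ and keeping all segments of the chosen colours. Let $\mu(p)$ be the expected number of marked faces of a $p$-sample. The function $\mu$ is nondecreasing.

A set of \emph{terminals} is a finite set $P$ that consists of all endpoints of $S$ and possibly some points outside $\bigcup S$. For any $T\subseteq S$, each terminal lies in the closure of exactly one face of $T$, which we call its face. Choose coordinates so that all terminals and crossings have distinct abscissae. The \emph{$T$-wall} of a terminal $u$ is obtained by drawing vertical rays up and down from $u$ and stopping each ray when it next meets a segment of $T$.

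The $T$-walls divide the faces of $T$ into open regions, called \emph{pieces}. A piece contains no endpoint of $S$, and it is convex because it has no reflex angle. It has at most two vertical sides. Each vertical side lies in a single wall and contains the terminal of that wall in its closure. Each wall borders at most three pieces.

\begin{lemma}\label{lem:faces}
The number of marked faces of $S$ is $O(m+\mu(1/2))$.
\end{lemma}

\begin{proof}
Take the endpoints of $S$ as terminals. At most $2m+1$ faces of $S$ are unbounded or incident with an endpoint. Every other marked face is a bounded convex polygon. With probability at least $1/4$, both segments through its leftmost vertex belong to a $1/2$-sample $T$. In that case, the vertex is the unique leftmost point of the closure of a piece in a marked face of $T$. Distinct polygons give distinct pieces.

Every piece is a whole face of $T$ or borders a wall. The expected number of pieces in marked faces is therefore at most $\mu(1/2)+6m$, and the lemma follows.
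\end{proof}

For terminals $u,v$, let $\delta(u,v)$ be the distance between their faces in the dual graph of $S$, that is, the least number of edges that must be crossed to pass from one face to the other. A generic straight path shows that $\delta(u,v)\le m$. Put
\[
p_t:=\tfrac12\,t^{-2/3}\qquad(t=1,2,\ldots).
\]
Har-Peled and Indyk~\cite{HarPeledIndyk} used random samples to estimate spanning trees under the crossing distance for lines. For segments, a path may escape around endpoints, and the following lemma needs a hypothesis on where the endpoints lie.

\begin{lemma}\label{lem:tree}
Suppose that the face of every terminal in $S$ is marked. Then $P$ has a spanning tree of total $\delta$-length at most
\[
O(\#P)+\sum_{t=1}^{m}\mu(p_t).
\]
\end{lemma}

\begin{proof}
Let $\kappa_t$ be the number of components of the graph on $P$ in which $u$ and $v$ are adjacent when $\delta(u,v)<t$. A minimum spanning tree has exactly $\kappa_t-1$ edges of length at least $t$, so its length is $\sum_{t=1}^m(\kappa_t-1)$. We claim that, for $0<p\le1$,
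\begin{equation}\label{eq:components}
\kappa_t\le\mu(p)+O\bigl(\#P\cdot e^{-pt/(12b)}\bigr).
\end{equation}
The lemma follows by taking $p=p_t$ and summing over $t$.

Let $T_1,T_2$ be independent $p/2$-samples, and construct the walls and pieces of $T_1$. A \emph{passage} from $u$ to $v$ is a piece with two vertical sides, lying in the walls of $u$ and $v$. We regard the sides as relatively open. A passage is \emph{long} if $\delta(u,v)\ge t$. It is \emph{free} if some path through it joins its two vertical sides and avoids the segments of $T_2$. There are $O(\#P)$ passages.

Suppose that two terminals have the same face in $T_1\cup T_2$. Choose a point on the wall of each, very close to the terminal, and join these points by a generic polygonal path in that face. Between consecutive visits to walls, the path stays in one piece. It either returns to the same wall or traverses a free passage. The two terminals are therefore connected by a chain of free passages.

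Since the faces of all terminals are marked, the graph of free passages on $P$ has at most as many components as $T_1\cup T_2$ has marked faces. Removing an edge from a graph adds at most one component. Hence
\[
\kappa_t\le\#\{\text{marked faces of }T_1\cup T_2\}+\#\{\text{long free passages}\}.
\]
The expectation of the first term is at most $\mu(p)$. It remains to estimate the second.

Call a wall \emph{heavy} if it meets more than $t/3$ segments of $S$. A vertical ray from a terminal can pass through $s$ segments only if the first $s$ segments on the ray lie outside $T_1$. These segments have at least $s/b$ colours, so this has probability at most $e^{-ps/(2b)}$. Thus a wall is heavy with probability $O(e^{-pt/(12b)})$. The expected number of passages that border a heavy wall is $O(\#P\cdot e^{-pt/(12b)})$.

Now fix $T_1$, and let $\tau$ be a long passage from $u$ to $v$ such that neither wall is heavy. Choose generic points $u',v'$ on its vertical sides, very close to $u,v$. The segment $u'v'$ crosses at least $t$ segments of $S$, and at least $t/3$ of these miss both walls. Each such segment has no endpoint in $\tau$, so it contains a full chord of the closure of $\tau$. This chord separates $u'$ from $v'$ and misses both vertical sides. It therefore separates the two sides from each other. Consequently, $\tau$ is free only if $T_2$ contains none of these segments, which has probability at most $e^{-pt/(6b)}$. This proves~\eqref{eq:components}.
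\end{proof}

We next remove the hypothesis on the endpoints and merge the marked faces into one. Merging faces by cutting small gaps is the device used for planar zones in~\cite{EGPPSS}.

\begin{lemma}\label{lem:planar}
The number of crossings on the boundaries of the marked faces of $S$ is
\[
O\Bigl(\alpha(m)\Bigl(m+\sum_{t=1}^{m}\mu(p_t)\Bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
On each segment, consider the edges that border a marked face. If there are fewer than two, delete the segment. Otherwise, choose a point in the first such edge and a point in the last, and keep only the part of the segment between these points. Let $S'$ be the resulting simple set, with the inherited colours.

A crossing on the boundary of a marked face is incident, on each of its two segments, with an edge bordering that face. Hence at most $2m$ of the crossings to be counted are lost, and we may assume that $S'\ne\emptyset$. Mark the faces of $S'$ that contain a marked face of $S$. Shortening and deleting segments can only merge faces, so $\mu(p)$ does not increase. Every endpoint of $S'$ now has a marked face.

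Let $P$ consist of the endpoints of $S'$ and one point in each of its marked faces. Lemma~\ref{lem:faces} gives $\#P=O(m+\mu(p_1))$. By Lemma~\ref{lem:tree}, the marked faces are connected in the dual graph of $S'$ by a set of
\[
w=O\Bigl(m+\sum_{t=1}^m\mu(p_t)\Bigr)
\]
distinct edges. Remove a small open interval from each of the corresponding edges of $S'$. This produces a simple set of at most $m+w$ segments, in which all remaining crossings to be counted lie on the boundary of one face. As $S'$ has $O(m^2)$ edges, $\alpha(m+w)=O(\alpha(m))$. Proposition~\ref{prop:face} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For each $J\subseteq X$ of size $d-2$, mark the faces of $S_J$ that contain a member of $V_2(X)$. Let $\mu_J$ be the associated function $\mu$.

Let $p\le1/2$, and include each element of $X$ in a set $R$ independently with probability $p$. The event $R\cap J=\emptyset$ has probability at least $2^{2-d}$. Conditioned on it, the segments of $S_J$ with colours in $R$ form a $p$-sample. A marked face of this sample either contains a component of $L_J\setminus\Delta_J$, or agrees with a popular $R$-pocket of $J$ up to finitely many points. By Alexander duality, $L_J\setminus\Delta_J$ has $1+\beta_1(\Delta_J)\le1+b$ components. Lemma~\ref{lem:pockets} and the estimate $\mathbb{E}\bigl[(\#R)^2\bigr]\le pn+p^2n^2$ now give
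\[
\sum_J\mu_J(p)=O(n^{d-2}+p^2n^{d-1}).
\]

Each set $S_J$ has at most $bn$ segments, and each crossing carries four $2$-corners in $L_J$. By Lemma~\ref{lem:planar},
\[
\#V_2(X)=O\Bigl(\alpha(n)\Bigl(n^{d-1}+\sum_{t=1}^{bn}\bigl(n^{d-2}+t^{-4/3}n^{d-1}\bigr)\Bigr)\Bigr)=O(n^{d-1}\alpha(n)).\qedhere
\]
\end{proof}

\section{Digraphs representing popular corners}\label{sec:digraph}

Fix $i$ with $3\le i\le d$. In this section, we bound the total loss of popular $i$-corners over all deletions of one plate.

\begin{theorem}\label{thm:discharge}
There is a constant $c$, depending only on $d$ and $b$, such that every $b$-system of $n$ plates satisfies
\[
\sum_{x\in X}\bigl(\#V_i(X)-\#V_i(X-x)\bigr)\le\Bigl(d-1-\frac1i\Bigr)\#V_i(X)+c\bigl(\#V_{i-1}(X)+n^{d-1}\bigr).
\]
\end{theorem}

We begin with a planar lemma that controls the exceptional corners. In a simple set of segments, a \emph{cap} consists of two non-collinear edges $uw$ and $uw'$ such that $u,w,w'$ are crossings and the line $ww'$ contains a segment through $w$. We call $u$ its \emph{apex} and $w,w'$ its \emph{feet}. The cap is \emph{broken} if $ww'$ is not an edge.

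\begin{lemma}\label{lem:caps}
A simple set of $m$ segments has at most $8m$ broken caps.
\end{lemma}

\begin{proof}
Let $T$ be the closed triangle $uww'$ of a cap. A segment that meets the interior of $T$ can leave $T$ only through the closed side $ww'$. Suppose that $T$ contains no endpoint. Then the segment through $w$ on the line $ww'$ covers that side. No segment crosses the side between $w$ and $w'$, since it would have to end in $T$. Thus the cap is not broken.

Assign each broken cap to an endpoint $e\in T$ at maximum distance from the line $ww'$. No segment contains an interior point of $T$ that is farther from this line, because it would have an endpoint in $T$ at least as far. Hence, for an open half-circle of directions, the ray from $e$ first meets the segments on $uw\cup uw'$.

A generic ray from $e$ first meets at most one edge, from one side. That side of the edge is the inner side of at most two caps, one with its apex at each end of the edge. So almost every direction belongs to at most two of the half-circles, and at most four caps are assigned to $e$.
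\end{proof}

An inner vertex is \emph{bad} if at least one of the following holds, and \emph{good} otherwise.
\begin{enumerate}[label=(B\arabic*)]
\item It is the first or last inner vertex on a component of $\Delta_K$ for some $K$ of size $d-1$.
\item It carries a member of $V_{i-1}(X)$.
\item It is a foot of a broken cap of $S_J$ for some $J$ of size $d-2$.
\end{enumerate}
Let $A$ be the set of members of $V_i(X)$ at good vertices. By (P3) and Lemma~\ref{lem:caps},
\begin{equation}\label{eq:good}
\#A\ge\#V_i(X)-O\bigl(\#V_{i-1}(X)+n^{d-1}\bigr).
\end{equation}

We define a digraph $G$ with $i$ arcs leaving each member of $A$. Let $\gamma=(v,\sigma)\in A$, where $v=L_I$, and let $x$ be in the support of $\gamma$. Move from $v$ along the line $L_{I-x}$ in the direction in which $\sign h_x=-\sigma_x$. Since (B1) fails, we reach a next inner vertex $v'=L_{I-x+y}$ without leaving $\Delta_{I-x}$. Define $\gamma'=(v',\sigma')$ by
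\[
\sigma'_a=\sigma_a\quad(a\in I-x),\qquad \sigma'_y=\sign h_y(v).
\]
The digraph $G$ has an arc labelled $x$ from $\gamma$ to the pair $(\gamma',x)$.

\begin{lemma}\label{lem:digraph}
The digraph $G$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The head of every arc belongs to $N_i$.
\item Every member of $N_i$ has in-degree at most $i$.
\item Every member of $A$ has at most one out-neighbour of in-degree $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep the notation above. For (i), let $\rho\in\{-1,1\}^{I-x}$ agree with the nonzero entries of $\sigma$ on $I-x$. Let $O_1$ and $O_2$ be the $d$-corners at $v$ that extend $\rho$ by $\sigma_x$ and $-\sigma_x$, respectively. Let $O_3$ be the $d$-corner at $v'$ that extends $\rho$ by $\sigma'_y$. By assumption, $O_1\subseteq C_X$. The open segment $vv'$ meets only the plates indexed by $I-x$, so a small displacement of it connects $O_2$ to $O_3$ outside $W_X$. The corners $O_1$ and $O_2$ are connected outside $W_{X-x}$. Thus $O_3\subseteq C_{X-x}$ for every $\rho$, which means that $\gamma'\in V_i(X-x)$.

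If $\gamma'$ belonged to $V_i(X)$, then $O_1$ and $O_2$ would both lie in $C_X$ for every $\rho$. Replacing $\sigma_x$ by $0$ would give a member of $V_{i-1}(X)$ at $v$, although (B2) fails. This proves (i).

For (ii), the corner $\gamma$ can be recovered from $(\gamma',x)$ and the element $y$ of the support of $\gamma'$. Indeed, $v$ is obtained from $v'$ by exchanging $y$ for $x$, and $\sigma_x=-\sign h_x(v')$. There are $i$ choices for $y$, and all of them occur if the in-degree is $i$.

For (iii), we first prove the following statement.
\begin{quote}
$(*)$\quad If $(\gamma',x)$ has in-degree $i$, and $z\ne x$ is in the support of $\gamma$, then $L_{I-z+y}$ is the first inner vertex after $v$ on the line $L_{I-z}$ in the direction in which $\sign h_z=\sigma_z$.
\end{quote}
The element $z$ is in the support of $\gamma'$. By the proof of (ii), the pair $(\gamma',x)$ has an in-neighbour at $w=L_{I-z+y}$, and $\sign h_z(w)=\sigma'_z=\sigma_z$. In $S_{I-x-z}$, both $v'v$ and $v'w$ are edges, and both $v$ and $w$ lie on segments of colour $x$. These edges therefore form a cap with apex $v'$. Since (B3) fails for $v$, the segment $vw$ is an edge, and $(*)$ follows.

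Suppose now that the arcs from $\gamma$ labelled $x_1\ne x_2$ both have heads of in-degree $i$. Let the corresponding inner vertices be $L_{I-x_1+y_1}$ and $L_{I-x_2+y_2}$. As $i\ge3$, the support of $\gamma$ contains a third element $z$. Applying $(*)$ to both arcs with this $z$ gives $y_1=y_2$. Applying $(*)$ to the arc labelled $x_2$ with $z=x_1$ then shows that $h_{x_1}$ has sign $\sigma_{x_1}$ at $L_{I-x_1+y_1}$. By the definition of the arc labelled $x_1$, this sign is $-\sigma_{x_1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discharge}]
Place one unit of charge on each member of $N_i$, and divide it equally among the in-neighbours of that member, if there are any. By Lemma~\ref{lem:digraph}, each corner in $A$ receives at least
\[
\frac1i+(i-1)\cdot\frac1{i-1}=1+\frac1i.
\]
Thus $\#N_i\ge(1+1/i)\#A$. The theorem now follows from~\eqref{eq:good} and Proposition~\ref{prop:deletion}.
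\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:zone}}

Both theorems are consequences of a bound for arbitrary systems of plates.

\begin{theorem}\label{thm:plates}
For $2\le i\le d$, every $b$-system of $n$ plates satisfies
\[
\#V_i(X)=O(n^{d-1}\alpha(n)).
\]
\end{theorem}

We need the counterpart of~\cite[Theorem~3]{WuGrunewald} in which the exponent of the error term exceeds the coefficient. Recurrences of this form also occur in~\cite{ESS,Tagansky}.

\begin{lemma}\label{lem:recurrence}
Let $0\le k<\ell$ and $c>0$. Suppose that nonnegative numbers $a_0,\ldots,a_n$ satisfy
\[
m(a_m-a_{m-1})\le ka_m+cm^\ell\qquad(1\le m\le n).
\]
Then there is an integer $m_0\ge1$, depending only on $k$ and $\ell$, such that $a_m\le Mm^\ell$ for $1\le m\le n$, where
\[
M=\max\Bigl\{\frac{2c}{\ell-k},\ \max_{m\le m_0}a_m\Bigr\}.
\]
\end{lemma}

\begin{proof}
The expression $m-k-m(1-1/m)^\ell$ tends to $\ell-k$. Choose $m_0>k$ so that it is at least $(\ell-k)/2$ for all $m>m_0$. The bound is immediate for $m\le m_0$. For larger $m$, induction gives
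\[
(m-k)a_m\le Mm(m-1)^\ell+cm^\ell\le Mm^\ell\Bigl(m\Bigl(1-\frac1m\Bigr)^\ell+\frac{\ell-k}2\Bigr)\le(m-k)Mm^\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plates}]
We use induction on $i$, starting from Theorem~\ref{thm:two}. Let $i\ge3$, and let $a_m$ be the maximum of $\#V_i(Y)$ over all $Y\subseteq X$ of size $m$. For $m<d$, we have $a_m=0$. For $m\ge d$, apply Theorem~\ref{thm:discharge} and the induction hypothesis to a set $Y$ attaining the maximum. This gives
\[
m(a_m-a_{m-1})\le\Bigl(d-1-\frac1i\Bigr)a_m+c'\alpha(n)\,m^{d-1},
\]
where $c'$ depends only on $d$ and $b$. Since $a_m\le3^d\binom md$, the numbers $a_m$ with $m\le m_0$ are bounded by a constant. Lemma~\ref{lem:recurrence}, with $k=d-1-1/i$, $\ell=d-1$ and $c=c'\alpha(n)$, yields $a_n=O(n^{d-1}\alpha(n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is that of~\cite{PachSharir}. For the upper bound, regard the simplices as a $1$-system and choose $o$ in the given cell. Every face on the boundary of the cell is bounded and so has a vertex. By general position, each vertex is incident with $O(1)$ faces. It is therefore enough to count vertices.

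A vertex that is not inner lies on at most $d-1$ simplices and is a vertex of their arrangement. There are $O(n^{d-1})$ such vertices in total. Each inner vertex on the boundary of the cell carries a member of $V_d(X)$. By Theorem~\ref{thm:plates}, there are $O(n^{d-1}\alpha(n))$ of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zone}]
Let $L_a$, for $a\in X$, be the hyperplanes, and assume that $n\ge d$. Every face then has a vertex, so it suffices to count the pairs formed by a cell of the zone and one of its vertices. Let $B$ be a large cube that contains all vertices in its interior. We construct an open semi-algebraic set $Z$ such that
\begin{enumerate}[label=(\alph*)]
\item $Z$ meets every cell of the zone, and its closure contains no vertex;
\item $Z$ has $O(1)$ components, and the sum of the Betti numbers of $(L_J\cap B)\setminus Z$ is $O(1)$ for every nonempty $J$.
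\end{enumerate}

Suppose first that $\Sigma=\{f=0\}$ is algebraic. After a small generic translation, $\Sigma$ contains no vertex and still meets every cell of the original zone. Take $Z=\{|f|<\eps\}$ with $\eps>0$ small. Then (a) holds, and (b) follows from the finiteness of the number of homeomorphism types.

Suppose next that $\Sigma$ bounds a convex set. If this set has empty interior, then it lies in a hyperplane and the algebraic case applies. Otherwise, choose a point of $\Sigma$ in each cell of the zone. Let $Q$ be the convex hull of these points and of $d+1$ affinely independent points of the convex set. The chosen points of $\Sigma$ lie on $\partial Q$. After a small generic translation, $\partial Q$ contains no vertex and still meets every cell of the zone. Shrink and expand $Q$ slightly about an interior point to obtain $Q^-$ and $Q^+$. Take $Z=(\operatorname{int}Q^+)\setminus Q^-$, and enlarge $B$ so that its interior contains $Q^+$. Then $Z$ is connected and satisfies (a). The set $(L_J\cap B)\setminus Z$ is the disjoint union of a convex set and a set homotopy equivalent to a point or a sphere, either of which may be absent. So (b) holds as well.

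In both cases, the sets $\Delta_a=(L_a\cap B)\setminus Z$ form a $b$-system with $b=O(1)$, and every vertex of the hyperplane arrangement is an inner vertex. The set $Z$ and the cells of the zone avoid all plates. By (a) and (b), these cells are contained in $O(1)$ components of $\R^d\setminus W_X$. The pairs that we are counting give distinct $d$-corners in these components. Applying Theorem~\ref{thm:plates} to each component finishes the proof.
\end{proof}

\section{Discussion and open problems}

Theorem~\ref{thm:plates} cannot be improved for $i=d$, since simplices attain the bound. It applies with $b=1$ to convex polytopes of dimension $d-1$ with any number of facets. Thus a cell formed by $n$ such polytopes in general position has $O(n^{d-1}\alpha(n))$ inner vertices, with a constant that depends on $d$ alone.

The factor $\alpha(n)$ enters our proof only through Proposition~\ref{prop:face}. For a single cell it is necessary, but we have no matching construction for Theorem~\ref{thm:zone}. The zone of a hyperplane has maximum complexity $\Theta(n^{d-1})$~\cite{ESS}.

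\begin{problem}
For $d\ge3$, is the complexity of the zone of a bounded-degree algebraic surface in an arrangement of $n$ hyperplanes always $O(n^{d-1})$?
\end{problem}

For curved surface patches of bounded description complexity, the bound $O(n^{d-1+\eps})$ on a single cell was proved by Halperin and Sharir~\cite{HalperinSharir} for $d=3$ and by Basu~\cite{BasuCell} in general. Lemma~\ref{lem:pockets} is topological in nature, whereas Lemmas~\ref{lem:tree} and~\ref{lem:digraph} rely on convexity and on the flatness of the plates.

\begin{problem}
Can the factor $n^{\eps}$ for curved patches be replaced by a function of $\alpha(n)$?
\end{problem}

The gain over the earlier bounds comes from Lemma~\ref{lem:pockets}. A sample of $r$ plates has only $O(n^{d-3}r^2)$ popular pockets, because the pockets on all unsampled plates inject into one common space of homology classes. The dependence on $r$ is quadratic, so the contributions of the different sampling rates form a convergent series. A joint count of this kind may also help with other bounds that carry a logarithm from a deletion recurrence, such as the one for unions of convex polyhedra in~\cite{AST}.

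\end{document}
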